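\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\fol}{\mathcal F}
\newcommand{\uu}{\mathcal U}
\newcommand{\pp}{\mathcal P}
\newcommand{\hh}{\mathbf H^3}
\newcommand{\rrrr}{\mathbf R}
\newcommand{\si}{S^2_\infty}
\newcommand{\pin}{\partial_\infty}

\begin{document}

\title{Sphere filling curves from the universal circle\\ of a taut foliation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\noindent
{\bf Abstract} $-$ A taut foliation has two sided branching if its leaf space in the universal cover is non Hausdorff in both directions. For any such foliation of a closed hyperbolic $3$-manifold, we show that the universal circle of Thurston and Calegari--Dunfield maps continuously and equivariantly onto the sphere at infinity. The map is uniformly finite to one. It follows that the fundamental group acts on this circle with pseudo-Anosov dynamics. The proof uses no transverse flow.
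}

\section{Introduction}

A taut foliation of a closed hyperbolic $3$-manifold $M$ provides two ideal boundaries for $\pi_1(M)$. One is the sphere at infinity $\si$. The other is Thurston's {\em universal circle} \cite{Th,CD}, which assembles the circles at infinity of all the leaves in the universal cover. For a fibration, Cannon and Thurston \cite{CT} showed that the circle maps onto the sphere by an equivariant Peano curve.

The $\rrrr$-covered case is well understood. There is a transverse regulating pseudo-Anosov flow \cite{Cal1,Fe1}. In proving that this flow is unique, Fenley \cite{Fe2} identified the universal circle with an ideal boundary of the orbit space, and described the action of each element of $\pi_1(M)$ on it. He showed in \cite{Fe4} that the flow is quasigeodesic and produces a sphere filling curve, and he did the same for foliations with one sided branching.

The remaining case, two sided branching, is the generic one. Here the universal circle is not unique. The standard one, defined from the foliation alone, is the {\em leftmost} circle of \cite{CD}. Calegari \cite[Question 10.2 and its remarks]{Cal3} pointed out that a map from a universal circle to $\si$ was missing even where individual leaves were known to extend continuously. Buckminster \cite[Question 1.1]{Bu} asks when such a map exists.

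There are two earlier results. If the foliation is almost transverse to a quasigeodesic pseudo-Anosov flow, then the ideal circle of that flow is a universal circle and has such a map \cite{Fe3,LMT,FLT}. For the leftmost circle, which can be different, Buckminster \cite{Bu} constructed the map for the weak foliations of non $\rrrr$-covered Anosov flows. Both results rest on a quasigeodesic flow. In this article we treat every foliation with two sided branching.

\vskip .1in
\noindent
{\bf Theorem} $-$ {\em Let $\fol$ be a cooriented taut foliation with two sided branching in a closed oriented hyperbolic $3$-manifold $M$, and let $\uu$ be its leftmost universal circle. There is a continuous, $\pi_1(M)$-equivariant surjection
$$\varphi:\uu\to\si,$$
and its point preimages are finite, of bounded cardinality. The map is compatible with the leaves: the inclusion of each lifted leaf $L$ extends continuously to $\pin L$, and the extension sends $\pi_L(u)$ to $\varphi(u)$ for every $u$ in the core of $L$.}
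\vskip .1in

Here $\pi_L:\uu\to\pin L$ is the monotone map of the universal circle, and the core is the set where it is not locally constant. Thus $\varphi$ is a Cannon--Thurston map for $\fol$ in the sense of \cite{Bu}. As a consequence, the dynamics found in \cite{Fe2} for $\rrrr$-covered foliations is still present with branching.

\vskip .1in
\noindent
{\bf Corollary} $-$ {\em The action of $\pi_1(M)$ on $\uu$ is minimal. Every nontrivial element has a power with a nonzero, uniformly bounded number of fixed points, which are alternately attracting and repelling.}
\vskip .1in

For Anosov foliations, Buckminster derived the statement about fixed points from a general finiteness theorem announced by Fenley, Mann and Potrie (see \cite{Bu}). We obtain finiteness directly. We use only one special property of the leftmost circle, which we call being {\em sorted}. The theorem holds for every sorted minimal universal circle, in particular for the rightmost one. We do not decide whether it holds for all universal circles.

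The plan is as follows. Each point $x\in\hh$ defines a probability measure $\nu_x$ on $\uu$, the pull back of the visual measure of its leaf. An arc $J\subset\uu$ then defines a region
$$X(J)=\{x\in\hh:\ \nu_x(J)\ge 1/2\}.$$
These regions meet many leaves and need not be connected. We prove that they are uniformly quasiconvex, and everything else follows quickly in section 7.

If quasiconvexity fails, there is a path of length about $r$ which joins two points of $X(J)$ and passes at distance $r$ from $X(J)$. In section 6 we count, with signs, the intersections of this path with the leaves. A linking argument gives exponentially many places where the count is nontrivial, while the places where it is complicated are subexponential in number. In the limit we obtain a {\em wall}: a properly embedded plane which meets an interval of leaves, each in a single geodesic.

Walls do occur with two sided branching, for instance in Anosov foliations. The walls we obtain have extra properties, and sections 3 to 5 exclude them. Section 3 shows that a family of walls without crossings must contain an open set of asymptotic walls. Section 4 uses this to exclude walls whose ends are fixed points of the extended cores. Section 5 shows that the remaining walls would be focused at a point of $\si$, and excludes them too.

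Several ideas come from elsewhere. Passing from crossing geodesics to the boundary of their hull is Thurston's way of producing transverse laminations \cite{Cal1,Fe1}. Cores of sides of leaves appear in \cite{Cal4}, and guts are used as in \cite{GK}. The flaring argument of section 5 is modelled on \cite{BF}, and quasiconvex sets are the route to Cannon--Thurston maps in \cite{Mi}.

\section{General facts about foliations and universal circles}

Let $\Gamma=\pi_1(M)$ act on $\hh$, and let $d$ be the hyperbolic distance. We may assume that the leaves are smooth \cite{Cal2}, and we fix a metric making them hyperbolic \cite{Can}. Geodesics and angles inside a leaf refer to that metric. A {\em leaf} is always a leaf in $\hh$, and $L_x$ is the leaf through $x$.

The following facts are standard \cite{Cal5}. Leaves are properly embedded planes, a transversal meets a leaf at most once, and the leaf space is a simply connected $1$-manifold. Write $A<B$ if a positive transversal goes from $A$ to $B$. Each leaf has a positive and a negative {\em side}, which we take to be closed. Two non separated leaves are incomparable and have disjoint sides of the same sign. If $A,A'$ are incomparable, there is a non separated pair both of whose leaves meet every path from $A$ to $A'$.

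By tautness every leaf has translates above and below any given leaf. Two sided branching means that there are two disjoint positive sides and two disjoint negative sides. Translating, we get three pairwise disjoint sides of either sign.

A {\em universal circle} \cite{CD} is a circle $\uu$ with an action of $\Gamma$ and equivariant monotone surjections $\pi_L:\uu\to\pin L$. Point preimages are called {\em fibers}. An arc is {\em visible} in $L$ if it is not contained in a fiber of $\pi_L$. The {\em core} $C(L)$ is the perfect set of points all of whose neighborhoods are visible in $L$. There are two axioms:
\begin{itemize}
\item The unit vector at $x$ pointing to $\pi_{L_x}(u)$ is continuous in $(x,u)$.
\item If $L,L'$ are incomparable, then $\pi_L$ is constant on $C(L')$.
\end{itemize}
We assume that $\uu$ is {\em minimal}: every nondegenerate arc is visible in some leaf. The leftmost circle has this property, see \cite{Bu}. The {\em germs} at $u$ are the two families of arcs $(u,u')$ and $(u',u)$. A germ is visible if all of its arcs are.

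Let $\nu_x(J)$ be the normalized visual measure of $\pi_{L_x}(J)$ seen from $x$. Then $\nu_x$ is an atomless probability measure with support $C(L_x)$. The function $\nu_x(J)$ is uniformly continuous in $x$, uniformly in $J$. Fix the lifts of a finite cover of $M$ by small flow boxes, called {\em boxes}, such that
\begin{equation}\label{box}
|\nu_x(J)-\nu_y(J)|<1/100\quad\text{for every arc $J$, if $x,y$ lie in one box.}
\end{equation}
A leaf meets a box in at most one plaque.

For a side $H$, let $C(H)$ be the closure of the union of the cores of the leaves in $H$. If $H^\pm$ are the sides of $L$, the {\em extended core} of $L$ is the closed set
$$C^*(L)=C(H^+)\cap C(H^-)\supset C(L).$$
If $A<L<B$, then $C^*(A)\cap C^*(B)\subset C^*(L)$.

\begin{lemma}\label{sides}
If $H,H'$ are disjoint sides of the same sign, then $C(H')$ lies in a closed arc which is invisible in every leaf of $H$. Consequently:

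(i) If $B,B'$ are non separated, then $\pi_B$ is constant on $C^*(B')$.

(ii) No point lies in $C(H)$ for three disjoint sides $H$ of the same sign.
\end{lemma}

\begin{proof}
Leaves of $H$ are incomparable with leaves of $H'$. Fix a leaf $B$ in $H$. An arc visible in a leaf is visible in nearby leaves, so the point $\pi_B(C(L))$ is locally constant for $L\subset H'$. Hence $\pi_B$ is constant on $C(H')$. Let $J$ be the smallest arc of that fiber containing $C(H')$. Its endpoints are identified in every leaf of $H$, so on $H$ the continuous function $\nu_x(J)$ takes only the values $0$ and $1$. It vanishes on $B$, hence on $H$.

This gives (i). If $u\in C(H)\cap C(H')$, then some germ at $u$ has all its arcs visible in leaves of $H$. That germ lies outside $J$, so it cannot do the same for $H'$. There are only two germs, which gives (ii).
\end{proof}

Call $\uu$ {\em sorted} if every fiber of every $\pi_A$ is a union of two closed arcs, possibly degenerate, one invisible in all leaves on the positive side of $A$ and the other invisible in all leaves on the negative side. Then a fiber contains at most four points of $C^*(A)$.

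\begin{lemma}
The leftmost universal circle is sorted.
\end{lemma}

\begin{proof}
We recall the construction in \cite[\S6]{CD}. Each $\zeta\in\pin A$ determines a special section $s_\zeta$ of the bundle of circles at infinity, based at $A$. These sections form a dense subset of $\uu$, on which $\pi_L$ is evaluation. A special section is built outward from its base leaf. It is leftmost among admissible sections going up and rightmost going down. On jumping between non separated leaves, it lands at a point which depends only on those two leaves. So its continuation beyond a leaf depends only on its value in that leaf.

Let $F$ be the fiber over $\zeta\in\pin A$, and let $s\in F$ be a special section. If $s$ is based on one side of $A$, then it agrees with $s_\zeta$ on the other side. The subarc of $F$ from $s$ to $s_\zeta$ has measure $0$ or $1$ at each point of that other side, and measure $0$ on $A$. So it is invisible there. By density, the two maximal subarcs of $F$ about $s_\zeta$ which are invisible from the respective sides cover $F$.
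\end{proof}

From now on $\uu$ is any sorted minimal universal circle.

\begin{lemma}\label{neck}
Two boxes are met, respectively, by the leaves of at most four non separated pairs. There is $C$ such that for any non separated pair $B,B'$ and any $R,r\ge1$, the points of a ball of radius $r$ which are within $R$ of both $B$ and $B'$ are covered by $re^{CR}$ boxes.
\end{lemma}

\begin{proof}
The leaves meeting both boxes form an interval. Each leaf of such a pair is an end of this interval in its own box. This proves the first statement.

The group stabilizing both $B$ and $B'$ acts discretely on $B$ and fixes the ideal point $\pi_B(C(B'))$. So it is cyclic or trivial. Fix a box $Q$. If $gQ$ is within $R$ of both leaves, then $(g^{-1}B,g^{-1}B')$ is one of $e^{CR}$ pairs, so $g$ lies in one of $e^{CR}$ cosets of this group. An orbit of a cyclic subgroup of $\Gamma$ has $O(r)$ points in a ball of radius $r$.
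\end{proof}

\begin{lemma}\label{proper}
Let $\ell$ be a geodesic of a leaf. Suppose that the leaves meeting the $\delta$-neighborhood of $\ell$ are pairwise comparable.

(i) Distance along $\ell$ is bounded in terms of $\delta$ and the distance in $\hh$.

(ii) No properly embedded half plane with boundary $\ell$ lies in a bounded neighborhood of $\ell$.
\end{lemma}

\begin{proof}
If (i) fails, there are pairs of points at bounded distance in $\hh$ and unbounded distance along such geodesics. After translation they converge to points in two leaves which are limits of the same sequence of leaves. The two leaves are distinct, or else the leafwise distances would be bounded. So they are non separated, contrary to the hypothesis.

By (i), nearest point projection from a bounded neighborhood of $\ell$ to $\ell$ has bounded jumps. So any path in that neighborhood from one end of $\ell$ to the other meets a fixed compact set. In a properly embedded half plane there are such paths avoiding any compact set.
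\end{proof}

\section{Families of walls}

A {\em wall} is a closed subset $P\subset\hh$ which is a union of geodesics $\ell_L\subset L$, depending continuously on $L$ in an open interval $I(P)$ of leaves. It is a properly embedded plane. Write $P_m\to P$ if each compact subinterval of $I(P)$ eventually lies in $I(P_m)$ and the geodesics converge uniformly over it. This topologizes sets of walls.

A $\Gamma$-invariant family of walls is {\em compact} if, whenever $x_m\in P_m$ and $x_m\to x$, a subsequence of $P_m$ converges to a member through $x$. Members of a compact family meet small balls in single discs. Hence paths in $P_m$ of bounded diameter starting at $x_m$ stay over a compact part of $I(P)$. A nonempty compact family contains a {\em minimal} one, in which every nonempty open set meets every orbit.

Two walls {\em cross} if one has points strictly on both sides of the other. This means that all four intersections of open sides are nonempty, so it is symmetric. Such points can be found in common leaves of the two walls, so crossing is an open condition.

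\begin{proposition}\label{fan}
Let $\pp$ be a minimal compact family of walls, no two of which cross.

(i) A $\Gamma$-invariant equivalence relation on $\pp$ which has a class with nonempty interior has only one class.

(ii) There are a leaf $A$, a point $\zeta\in\pin A$, and a nonempty open set of walls in $\pp$ whose geodesics in $A$ have $\zeta$ as an endpoint.
\end{proposition}

\begin{proof}
{\underline{Step 1}} $-$ The stabilizer of a wall $P$ is cyclic or trivial.

Otherwise the subgroup preserving the orientation of the geodesics is not cyclic. As $\Gamma$ contains no $\mathbf Z^2$, this subgroup acts on $P$ like a nonelementary Fuchsian group. Let $g$ be a hyperbolic element of it. If $g$ fixes a leaf of $I(P)$, it preserves a geodesic $\ell_L$. If not, it preserves a line in $P$ meeting each $\ell_L$ once. Three suitable translates of this line bound pairwise disjoint half planes. In the product $P=\rrrr\times I(P)$ that is impossible for three horizontal lines, and also for three graphs over $I(P)$.

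\vskip .05in
{\underline{Step 2}} $-$ The walls can be pushed apart to give a lamination of $M$.

This is the usual splitting of a branching lamination, compare \cite{BI,Cal4}. Walls through a small chart are nearly parallel graphs. Since they do not cross, their sides are nested, so they form a compact linearly ordered set. Choose a continuous strictly increasing function $h$ on this set. Push each wall $P$ for time $h(P)$ along a small leafwise vector field, transverse to the graphs and supported in the chart. This preserves the order and separates distinct walls where the field is nonzero. Repeat in finitely many charts covering $M$.

By Step 1 the lamination has no closed leaf. By minimality it then has no isolated leaf.

\vskip .05in
{\underline{Step 3}} $-$ Proof of (i).

By minimality all classes are open, so sufficiently close leaves of the lamination are equivalent. Let $N$ be the completion of a complementary region. It is irreducible with incompressible boundary, because the lifted leaves are properly embedded planes. Cut $N$ along finitely many annuli into compact pieces and $I$-bundles whose fibers join equivalent walls. The fibers are short, so upstairs they join distinct walls. Hence an annulus with null homotopic core cuts off a ball $D^2\times I$. Transfer this ball to the piece on the other side of the annulus.

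After finitely many steps all annuli are essential. By Step 1 a compact piece now meets $\partial N$ in annuli. So it is bounded by tori, and is a solid torus. Each of its lifts has connected boundary. It follows that all walls bounding a lift of $N$ are equivalent. The class therefore extends to a locally constant function on $\hh$, which proves (i).

\vskip .05in
{\underline{Step 4}} $-$ Proof of (ii).

Some wall $P$ has a nontrivial stabilizer. Otherwise Step 3 shows that all complementary regions are products, and we have an essential lamination by planes. By a theorem of Gabai this occurs only in the $3$-torus, see \cite{Li}.

Choose $g\ne1$ preserving $P$ and the orientation of its geodesics. Fix a side of $P$ from which walls accumulate. Let $O$ be the set of walls between $P$ and a very close wall on that side. Then $O$ has nonempty interior. Replacing $g$ by $g^{-1}$ if necessary, we have $gO\subset O$.

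Suppose that $g$ fixes a leaf $A\in I(P)$. Then $\ell_A$ is its axis. A nearby geodesic on one side of the axis crosses its $g$-translate, unless it shares an endpoint with the axis. So $O$ is covered by two closed sets, one for each endpoint. One of them has interior, and (ii) holds.

Suppose instead that $g$ acts freely on $I(P)$, say upward. Fix $x\in P$. We may assume that all walls of $O$ are close to $P$ over $[L_x,gL_x]$. Since $gO\subset O$, each of them meets all leaves of $I(P)$ below $L_x$, and passes within leafwise distance $1$ of $g^{-n}x$ for all $n\ge0$.

Say that two walls have the {\em same past} if their intervals share an initial subinterval. Not all walls in $\pp$ have the same past, since there are two disjoint negative sides and each contains the past of some wall. By (i), some wall in the interior of $O$ has a different past from $P$. Its interval then contains a limit $A$ of the leaves $g^{-n}L_x$. The same is true for an open set of walls in $O$. A subsequence of the points $g^{-n}x$ converges to some $\zeta\in\pin A$, and $\zeta$ is an endpoint of the geodesic in $A$ of each of these walls. If $g$ moves $I(P)$ downward, use futures and positive sides.
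\end{proof}

\section{Walls spanned by points of the universal circle}

For distinct $a,b\in\uu$ let $W(a,b)=\{x:\nu_x([a,b])=1/2\}$. This closed set is the union of the geodesics from $\pi_L(a)$ to $\pi_L(b)$, over the open set of leaves where these points differ.

Call a component of $W(a,b)$ a {\em core wall} if $a,b\in C^*(L)$ for every leaf $L$ that it meets. By Lemma \ref{sides}(i) these leaves contain no non separated pair. So they form an interval, and the component is a wall. We call $a$ and $b$ {\em labels} of the wall. A wall has at most eight labels. Extended cores are closed, so core walls form a compact family, and limits of labels are labels.

\begin{proposition}\label{nocore}
There are no core walls.
\end{proposition}

\begin{proof}
{\underline{Step 1}} $-$ Crossing core walls have the same interval.

Let $P,P'$ cross, with labels $a,b$ and $a',b'$. The two pairs are linked in $\uu$, for otherwise $\nu_x([a,b])-1/2$ would not change sign on $P'$. Suppose that $A\in I(P)$ is a frontier leaf of $I(P)\cap I(P')$, say above it. Then $a',b'$ lie in one fiber of $\pi_A$. This fiber contains one of $a,b$ between them, say $a$.

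As $a\in C^*(A)$, it is interior to neither of the two arcs that sort the fiber. So it is their common endpoint. Hence one of $a',b'$, say $b'$, is identified with $a$ in every leaf below $A$. In every common leaf the geodesic of $P'$ then lies on the closed side of $P$ determined by $a'$. This contradicts crossing.

\vskip .05in
{\underline{Step 2}} $-$ If there is a core wall, there is one which no core wall crosses.

Take a class of the equivalence relation generated by crossing. Its walls have a common interval $I$. Choose a pair of labels for each, and let $Z$ be the closure of the set of these labels. Then $Z\subset C^*(L)$ for all $L\in I$. In a frontier leaf of $I$ each pair is identified, and linked pairs have the same image. So all of $Z$ lies in one fiber there.

Such a frontier leaf exists, since $\fol$ is not $\rrrr$-covered. Let $(a,b)$ be the complementary arc of $Z$ containing the complement of that fiber. In nearby leaves of $I$ the points $a,b$ are distinct. They span a core wall $P_0$ with $I(P_0)\subset I$, which no member of the class crosses.

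Suppose that a core wall $P$ crosses $P_0$. Then $P$ is not in the class, so it crosses no member. Each member lies in a closed side of $P$, and members which cross lie in the same side. So the whole class lies in one closed side of $P$. In each leaf of $I(P)=I(P_0)$, this side contains the convex hull of $\pi_L(Z)$, and hence the geodesic of $P_0$. This is a contradiction.

\vskip .05in
{\underline{Step 3}} $-$ Conclusion.

Uncrossed core walls form a compact family. Let $\pp$ be a minimal subfamily. For $P\in\pp$ let $\Lambda(P)$ be the set of points which label every wall of $\pp$ near $P$. Proposition \ref{fan}(ii) gives an open set of walls, each having a label among the at most four points of $C^*(A)$ over $\zeta$. So one of these points labels an open set of walls, and $\Lambda$ is somewhere nonempty.

The finite set $\Lambda(P)$ can only increase under small perturbation of $P$. By minimality its cardinality is constant, so $\Lambda$ is locally constant. By Proposition \ref{fan}(i) it is constant. Thus some point labels every wall of $\pp$. It lies in $C(H)$ for every negative side $H$, since $H$ contains the negative side of a leaf meeting one of these walls. This contradicts Lemma \ref{sides}(ii).
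\end{proof}

\begin{lemma}\label{thin}
There is $\rho$ with the following property. Let $K$ be an open interval of leaves, and let $a,b\in C^*(L)$ for all $L\in K$. Then each point of $W(a,b)$ over $K$ is joined, by a path in $W(a,b)$ of diameter at most $\rho$, to a leaf outside $K$ which is a limit of $K$ at one of its two ends.
\end{lemma}

\begin{proof}
Suppose that there are $x_m\in W(a_m,b_m)$ which no path of diameter $m$ joins to a leaf whose extended core misses $a_m$ or $b_m$. Translate so that $(x_m,a_m,b_m)\to(x,a,b)$. By Proposition \ref{nocore}, a path in $W(a,b)$ joins $x$ to a leaf $L$ with, say, $a\notin C^*(L)$. For large $m$ a nearby path in $W(a_m,b_m)$ joins $x_m$ to $L$, and $a_m\notin C^*(L)$. This is a contradiction.

So a path of bounded diameter leaves $K$. By Lemma \ref{sides}(i), its first leaf outside $K$ cannot be non separated from a leaf of $K$.
\end{proof}

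\section{Curtains}

Orient the geodesics of a wall continuously. Let $F^-_L,F^+_L$ be the fibers over the two ends of $\ell_L$. Let $\alpha_L,\beta_L$ be the complementary open arcs on the left and on the right.

A {\em curtain} consists of an oriented wall $P$, a closed set $V\subset\uu$, a point $j\in V$, and a closed set of leaves in $I(P)$ called {\em rungs}. The complementary intervals of the rungs are called {\em strips}. We require:
\begin{itemize}
\item[(C1)] For every $L\in I(P)$, each of $F^\pm_L$ meets $V\cap C(L)$ or $\{j\}\cap C^*(L)$.
\item[(C2)] For every rung $A$ we have $V\subset F^-_A\cup F^+_A$.
\item[(C3)] Each strip is a union of at most two intervals. Over each of them $P$ is spanned by two fixed points of $V$, which lie in $C^*(L)$ for all interior leaves $L$.
\end{itemize}

Curtains form a compact family. To see this, take a box meeting $P$ and move through its leaves. Up to the first rung $A$, the geodesic is spanned by at most two successive pairs of points. After that its ends are images of points of $F^-_A$ and $F^+_A$. By uniform continuity of $\nu$ the geodesics vary equicontinuously, and by \eqref{box} they do not escape. As $P$ is closed, $I(P)$ contains all leaves of the box. So limits are walls, and Lemma \ref{proper} applies uniformly to their geodesics. Taking limits of $V$, of $j$ and of the rungs preserves (C1)--(C3).

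Each rung partitions $V$ into $V\cap F^-_A$ and $V\cap F^+_A$. By \eqref{box}, rungs through one box meeting $P$ give the same ordered partition. A strip between two rungs is {\em active} if they give different ordered partitions.

\begin{lemma}\label{ladder}
The lower rungs of the active strips form a sequence $A_i$, $i\in\mathbf Z$, leaving $I(P)$ in both directions. There is a uniform $\rho_1$ such that each point of $P$ over $[A_i,A_{i+1}]$ is joined to both $\ell_{A_i}$ and $\ell_{A_{i+1}}$ by paths in $P$ of diameter at most $\rho_1$.
\end{lemma}

\begin{proof}
If a half of $P$ had no rungs, then a smaller half would be spanned by two points as in (C3). By Lemma \ref{thin} it would lie within $\rho$ of its boundary, contradicting Lemma \ref{proper}(ii). So rungs are cofinal in both directions. By compactness every point of a curtain is joined to a rung by a path in $P$ of bounded diameter.

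Suppose that a half of $P$, say an upper half, has no active strip. All its rungs give the same partition $V=V^-\sqcup V^+$. A point of $V^+\cap C(A)$ is an endpoint of $F^+_A$, so it is one of the two extreme points of $V^+$. By (C1), one of these two points or $j$ lies in $V^+\cap C^*(A)$ for cofinally many rungs $A$. It therefore lies in $C^*(L)$ for all sufficiently high $L\in I(P)$. The same holds for $V^-$.

We get two points which span all high rung geodesics and lie in the extended cores of all high leaves. They are identified in any leaf at the upper end of $I(P)$, because $P$ is closed. By Lemma \ref{thin}, all high rung geodesics lie within $\rho$ of one of them. Then a half of $P$ lies in a bounded neighborhood of its boundary, again contradicting Lemma \ref{proper}(ii).

So every half contains an active strip. Different partitions at two rungs persist in nearby curtains. By compactness, from any point of any curtain, paths of bounded diameter cross active strips above it and below it. Finally, a box meeting $P$ meets at most one $A_i$.
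\end{proof}

\begin{lemma}\label{separate}
There are uniform $\epsilon>0$ and $k$ such that $d(A_i,A_{i+k})\ge\epsilon$.
\end{lemma}

\begin{proof}
Otherwise there are curtains in which longer and longer runs of the $A_i$ meet a single box. Base each at a point of the middle geodesic far from that box, and take a limit. We obtain a curtain $P$ with the following property:

\vskip .05in
\noindent
$(*)$ \ There are boxes $Q_m$, leaving every compact set, such that each leaf of $I(P)$ meets $Q_m$ for all large $m$.
\vskip .05in

\noindent
By a diagonal argument, every limit of translates of $P$ also satisfies $(*)$.

A curtain satisfying $(*)$ has a germ which is visible in all of its leaves. Indeed, fix $L\in I(P)$. Along a subsequence, points $z_m\in Q_m\cap L$ converge to a point of $\pin L$. The measures $\nu_{z_m}$ concentrate just outside the fiber over that point. So along a further subsequence, every arc of one germ eventually has measure greater than $1/3$. By \eqref{box} this germ is visible in every leaf of $I(P)$.

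By (C2) and (C3), each $L$ has a neighborhood of leaves $L'$ for which there are points $s^\pm\in F_L^\pm\cap F_{L'}^\pm$. Then $\alpha_L,\alpha_{L'}$ lie in one arc between $s^-$ and $s^+$, and $\beta_L,\beta_{L'}$ lie in the other. So the germ lies in $\alpha_L$ for all $L$, or in $\beta_L$ for all $L$.

Take an active strip $(A,A')$ of $P$, and suppose for instance that $F^-_A$ meets $F^+_{A'}$. Let $B$ be the leaf between the two pieces of the strip, or $B=A$ if there is one piece. The set $F^-_A\cup F^+_{A'}\cup F^+_B$ is connected and meets $F^+_A$. So it contains $\alpha_A$ or $\beta_A$. Say
\begin{equation}\label{lost}
\alpha_A\subset F^+_{A'}\cup F^+_B .
\end{equation}

Suppose that $\beta_L$ is not constant. Then it differs for two leaves $L,L'$ with common points $s^\pm$. After exchanging them if necessary, a terminal subarc of $\beta_L$ is invisible in $L'$. Move the base point along $\ell_L$ toward that end and take a limit of translates. By Lemma \ref{ladder} the leaves $A,A',B,L,L'$ converge to leaves of the limit curtain. In the limit \eqref{lost} still holds, and all of $\beta_L$ is invisible in $L'$. So no germ is visible in all leaves, contradicting $(*)$.

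Hence $\beta_L$ is constant. Its endpoints lie in every core $C(L)$ and span $P$. This contradicts Proposition \ref{nocore}.
\end{proof}

\begin{proposition}\label{nocurtain}
There are no curtains.
\end{proposition}

\begin{proof}
Write $\ell_i=\ell_{A_i}$. The leaves $A_i$ are nested, so by Lemma \ref{separate} the distance $d(A_i,A_{i'})$ grows linearly in $|i-i'|$. Hence a {\em chain}, meaning a sequence $x_i\in\ell_i$ with bounded steps, is a quasigeodesic.

Say that $P$ is {\em focused upward} at $\xi\in\si$ if, for each $x\in P$ and each $B\in I(P)$ below $x$, the ray $[x,\xi)$ stays within $\rho_2$ of the positive side of $B$. Here $\rho_2$ is a large uniform constant. Focusing downward is defined in the same way. Both conditions are closed.

We first find a focused curtain. If all ascending chains of $P$ with steps at most $\rho_1$ have the same limit, then $P$ is focused upward. Otherwise take two such chains $(a_i),(b_i)$ with different limits. Let $\tau_i$ be the segment of $\ell_i$ from $a_i$ to $b_i$. Its length tends to infinity. By Lemmas \ref{ladder} and \ref{proper}(i), each $\tau_i$ projects to a path with bounded jumps in $\ell_{i\pm1}$ joining the ends of $\tau_{i\pm 1}$. So consecutive segments are at uniformly bounded Hausdorff distance. Each point of $\tau_i$ therefore starts a descending chain ending in $\tau_0$. Base $P$ at the midpoint of $\tau_i$, let $i\to\infty$, and translate. The limit curtain is focused downward at the limit of the translates of $\tau_0$.

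Let $\pp$ be a minimal compact family of walls of focused curtains, say focused upward. If $x\in P$ lies above $A_i$ with $i$ large, the ray $[x,\xi)$ stays far from a fixed base point. So $x$ is visually close to $\xi$. The part of $P$ over $[A_0,A_i]$ is at bounded distance from $\ell_i$. It follows that {\em every upper half of $P$ has limit set $\{\xi\}$}. Write $\xi=\xi(P)$.

The function $\xi$ is not constant on any nonempty open subset of $\pp$. Otherwise it would be locally constant, by minimality. The stabilizer of $\xi(P)$, which is cyclic or trivial, would then act cocompactly on the pointed walls with that focus. So $P$ would lie near a geodesic of $\hh$. Both rays of $\ell_0$ converge to $\xi(P)$, and this contradicts Lemma \ref{proper}(i).

Walls of $\pp$ which meet have the same focus. This is clear if they share a geodesic. If not, follow upward the crossing point of their geodesics. Since walls are closed, this path goes to infinity inside upper halves of both, and so converges to both foci.

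Crossing is an open condition, so no two walls of $\pp$ cross. Proposition \ref{fan}(ii) now gives an open set of walls with asymptotic rays. These have the same focus, a contradiction.
\end{proof}

\section{Intersections between a path and the leaves}

\begin{proposition}\label{qc}
There is $R_0$ such that, for every closed arc $J$, each geodesic of $\hh$ between points of $X(J)$ lies within $R_0$ of $X(J)$.
\end{proposition}

We assume that this fails and construct a curtain. There is then a sequence of arcs $J$, and of geodesics with ends in $X(J)$, whose farthest point $o$ from $X(J)$ is at distance $r\to\infty$. We usually omit the index $n$ of this sequence. Constants $C$ do not depend on it.

Move along the geodesic a distance $3r$ from $o$ in each direction, stopping at an endpoint if we reach one, and take nearest points of $X(J)$. We obtain $p,q\in X(J)$ within $4r$ of $o$, making an angle at least $\pi/2$ at $o$. Choose an embedded path $\sigma$ from $p$ to $q$, following $[p,o]\cup[o,q]$ within distance $1$. We take it to consist of $D\le Cr$ transverse {\em edges}, each inside a box.

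An edge $e$ has a sign $\varepsilon_e=\pm1$, according to its direction. It {\em crosses} $L$ if it meets $L$ at a point $z_e$ other than its upper endpoint. Let $m(L)$ be the sum of the signs of the edges crossing $L$. If $m(L)\ne0$, then $p$ and $q$ lie on different sides of $L$, so $J$ meets $C(H)$ for both sides $H$ of $L$.

Let $\nu_e$ be the measure at some point of $e$. Let $V$ consist of a point $u_J\in J$ and, for each edge, four points dividing $\uu$ into arcs of $\nu_e$-measure $1/4$.

\vskip .05in
\noindent
{\bf Seams and slabs.} Say that a non separated pair meets $\sigma$ if both its leaves do. There are at most $CD^2$ such pairs. Each is the limit of a monotone family of leaves. Choose a member of the family, the {\em companion} of the pair, which passes within $1/r$ of every point of $B(o,r)$ lying in a limit leaf of the family. This is possible because only finitely many limit leaves meet the closed ball.

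The {\em seams} are the leaves through vertices of $\sigma$, the leaves of non separated pairs meeting $\sigma$, and the companions. Remove the seams from the set of leaves meeting $\sigma$, and call the components {\em slabs}. The leaves meeting a given edge form an open and closed subset of what remains. So a slab is an open interval, and the same edges cross all its leaves.

Let $E\subset\hh$ consist of the following points:
\begin{itemize}
\item the centers of the ideal triangles spanned in seams by triples of $V$;
\item for each slab and each quadruple of $V$, the centers of the lowest and of the highest regular ideal quadrilateral that it spans in a leaf of the slab, when these exist.
\end{itemize}
Then $|E|\le r^C$. The {\em clearance} of $y$ is the supremum of the $R$ such that $B(y,R)$ lies in $B(o,r)$, misses $\sigma\cup E$, and does not meet both leaves of a non separated pair meeting $\sigma$.

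\begin{lemma}\label{exit}
Let $L_1<L_2$, with $L_1$ in a slab and $L_2$ outside it. Let $B$ be the first leaf of $[L_1,L_2]$ outside the slab. One of the following holds.

(a) Some fiber of $\pi_B$ has $\nu_e$-measure at least $0.99$ for every edge $e$ crossing the slab, and meets $J$ if $m(L_1)\neq0$.

(b) The part of the slab above $L_1$ is $[L_1,B)$, and every point of $B\cap B(o,r)$ is within $1/r$ of a seam.

The same holds in the downward direction.
\end{lemma}

\begin{proof}
Each edge crossing the slab meets a limit leaf of the increasing family $[L_1,B)$. Suppose that they all meet the same one, $B'\ne B$. If $m(L_1)\neq0$, then one of $p,q$ lies on the positive side of $B'$, because every edge through the leaves just below $B'$ crosses the slab. So (a) follows from Lemma \ref{sides} and \eqref{box}.

Otherwise the slab ends there. Either $B$ meets $\sigma$, and so is a seam, or two of these limit leaves form a non separated pair meeting $\sigma$. In the second case use its companion.
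\end{proof}

For $x\in B(o,3r/4)\setminus\sigma$, let $\theta_e(x)$ be the oriented angle at $x$, in the leaf $L_x$, from $\pi_{L_x}(u_J)$ to $z_e$. Put
$$\theta(x)=\sum_{e\ {\rm crosses}\ L_x}\varepsilon_e\,\theta_e(x)\ \in\ \rrrr/2\pi\mathbf Z .$$

\begin{lemma}\label{link}
For large $r$ there is $x$ with clearance at least $\sqrt r$ such that $\theta(x)$ is at distance at least $\pi/2$ from $0$.
\end{lemma}

\begin{proof}
We first show that the discontinuities of $\theta$ are uniformly small. Since $X(J)$ misses $B(o,r)$, the set $X(J)\cap L_x$ and the arc $\pi_{L_x}(J)$ together have visual size tending to $0$, as seen from $x$.

Let $x_k\to x$, with leaves converging monotonically to $L_x$. Group the crossing points according to the leaf $B$ containing their limit. For $B=L_x$ the contributions converge to $\theta(x)$, apart from small terms if $p$ or $q$ lies in $L_x$. For $B\ne L_x$ all directions in the group converge to $\pi_{L_x}(C(B))$. The signs in such a group add up to $0$, unless exactly one of $p,q$ lies on the side of $B$ away from $L_x$. This happens for at most two leaves $B$. When it does, the sum is $\pm1$, and the limit direction lies in $\pi_{L_x}(J)$ by Lemma \ref{sides}. So the jump is small.

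Thus $\theta$ is uniformly close to a continuous circle valued map. It has degree $\pm1$ on a small leafwise meridian of $\sigma$.

On the sphere of radius $r/2$ about $o$, consider the circles at angle $t\in[1/2,1]$ from the direction of $p$. Each links $\sigma$ once, and is at distance at least $r/3$ from it. By Lemma \ref{neck} and the bound on $|E|$, the points of these circles with clearance less than $\sqrt r$ are covered by $e^{C\sqrt r}$ boxes. Each such box has visual size at most $Ce^{-r/2}$ from $o$. So some circle misses them all. On it $\theta$ has degree $\pm1$.
\end{proof}

\noindent
{\bf Limits.} Take base points $y_n$ with clearance tending to infinity, and translate them into a compact set. All limits are taken along a fixed nonprincipal ultrafilter, and ``almost all $n$'' refers to it. Let $V_\infty$ be the limit of the sets $V$.

Since $X(J)$ leaves every compact set, $\nu_x(J)\to0$ for every $x$. By minimality of $\uu$ the arcs $J$ converge to a single point $j\in V_\infty$. If $m(L)\ne0$ for almost all $n$, then $j\in C^*(L)$.

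A {\em seam limit} is a leaf which is a limit of seams. The clearance has two immediate consequences:
\begin{itemize}
\item In a seam limit, the image of $V_\infty$ has at most two points.
\item Any two leaves which meet $\sigma$ for almost all $n$ are comparable.
\end{itemize}

Let $A$ be a seam limit in which $V_\infty$ has two images, and let $\ell_A$ join them. Pick $y\in\ell_A$. Let $Y$ be an arc, not containing $j$, whose endpoints map to the ends of the perpendicular to $\ell_A$ at $y$. Put
$$\Phi(L)=\sum\{\varepsilon_e:\ e\text{ crosses }L,\ \nu_e(Y)>1/2\}.$$
Call $A$ a {\em flux leaf} if $\Phi(A)\ne0$ for almost all $n$. This does not depend on $y$.

\begin{lemma}\label{constant}
For almost all $n$, $\Phi$ is constant on the leaves of any given box $Q$ containing $y$. In particular, if $A$ is a flux leaf then all these leaves meet $\sigma$.
\end{lemma}

\begin{proof}
Seen from any point of $Q$, the arcs from the endpoints of $Y$ to $V$ have measure at least $0.2$. Let $z\in\sigma$. Suppose that $L_z$ meets $Q$, or is incomparable with a leaf meeting $Q$. Then some arc has $\nu_z$-measure at least $0.9$, and measure less than $0.1$ seen from a point of $Q$. In the first case this is because $z$ is far from $Q$, and in the second we take a fiber. The arc contains a point of $V$, so it misses the endpoints of $Y$. Hence $\nu_z(Y)\le0.1$ or $\nu_z(Y)\geq0.9$.

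For leaves $L<L'$ meeting $Q$, this applies to every point of $\sigma$ in the closed region between them. The alternative is constant along each subpath in that region. At $p$ and $q$ it is the first one, since $Y$ misses $J$. So each subpath of the second kind contributes equally to $\Phi(L)$ and $\Phi(L')$.
\end{proof}

Now let $L$ be a leaf which is not a seam limit. Suppose that $L_n\to L$ are leaves meeting $\sigma$, and let $K_n$ be the slab of $L_n$. The {\em jumps} of $L_n$ are the directions of the crossing points $z_e$, together with $\pi_{L_n}(u_J)$ if $m(L_n)\ne0$. By Lemma \ref{exit}, either all jumps converge to one point of $\pin L$, or $K_n$ contains a fixed neighborhood of $L$ for almost all $n$.

Assume the latter. Let $K$ be the open interval of leaves having a neighborhood contained in $K_n$ for almost all $n$. For each edge $e$ crossing $K_n$, choose $v_e\in V$ in a shortest arc of $\nu_e$-measure $1/3$, using a fixed metric on $\uu$. The crossing points in $L$ go to infinity, so their measures concentrate at the two ends of a fiber. Hence these arcs shrink to points.

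Let $S_0$ be the closure of the set of limits of the $v_e$. By \eqref{box}, $S_0$ lies in the core of every leaf of $K$. Let $S=S_0\cup\{j\}$ if $m\ne0$ on $K_n$, and $S=S_0$ otherwise. Then $S\subset V_\infty\cap C^*(L')$ for all $L'\in K$, and the jumps in $L'$ converge into $\pi_{L'}(S)$.

Give $v_e$ the weight $\varepsilon_e$ and $u_J$ the weight $-m$. The {\em flux} of a clopen subset of $S$ is the total weight near it, regarded as a sequence of integers for almost all $n$. It is additive and vanishes on $S$.

An {\em end leaf} is a leaf outside $K$, which is a limit of leaves of $K$, and in which $S$ has more than one image. By Lemma \ref{sides}(i) it lies at the upper or the lower end of $K$. Apply Lemma \ref{exit} to small intervals about an end leaf $B$. Alternative (a) would collapse $S$ in $B$. So (b) holds: $B$ is a seam limit, and $K_n$ ends inside any given neighborhood of $B$.

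Thus $B$ divides $S$ into two clopen intervals. Call this partition a {\em cut}. By Lemma \ref{constant}, its two parts have nonzero flux exactly when $B$ is a flux leaf. Otherwise call it a {\em null cut}. Two cuts {\em cross} if all four intersections of their parts are nonempty. Distinct end leaves at the same end of $K$ are incomparable, so their cuts do not cross.

\begin{lemma}\label{cuts}
(i) For $L\in K$ we have $\pi_L(S)\ne\pin L$.

(ii) If two cuts cross, then they have parts $\{a,j\}$ and $\{j,b\}$, where $a,b\in S_0$ and $j\notin S_0$. Moreover $a,j,b$ lie in one fiber of some leaf $L_0\in K$.
\end{lemma}

\begin{proof}
Let $s_1,\dots,s_4\in S$ be in cyclic order, with no three identified in a leaf of $K$. Their images have a cross ratio
$$\chi=\frac{|s_1-s_2|\,|s_3-s_4|}{|s_2-s_3|\,|s_4-s_1|}\in[0,\infty],$$
which is continuous on $K$. We claim that if a cut separates $\{s_1,s_2\}$ from $\{s_3,s_4\}$, then $\chi\le1$ throughout $K$.

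Suppose that the end leaf $B$ is an upper one, and that $\chi>1$ at $L\in K$. Approximate the $s_i$ by points of $V$. Their cross ratio exceeds $1$ at $L$. It is close to $0$ near $B$, where $K_n$ ends. So there is a highest leaf of $K_n$ where it equals $1$, and this leaf stays in a compact part of $K$. The centers of the corresponding regular quadrilaterals converge. They belong to $E$, contradicting the clearance. This proves the claim.

If $\pi_L(S)=\pin L$, then $S_0=C(L)$. By Lemma \ref{thin} some cut splits $S_0$. Both parts are perfect, and their four extreme points have $\chi=\infty$ in $L$. This proves (i).

Two crossing cuts come from opposite ends of $K$. Choose a point in each of the four intersections. By the claim, three of them are identified in some leaf of $K$. A fiber contains at most two points of $S_0$, namely its endpoints. So the three points are $j$ and its two neighbors $a,b$ in $S$, with $j$ interior to the fiber. This holds for every choice, so three of the intersections are $\{a\},\{j\},\{b\}$.
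\end{proof}

\begin{lemma}\label{strip}
Suppose that $Z\subset S$ is clopen with nonzero flux, and that $Z$ and $S\setminus Z$ have disjoint images in some $L\in K$. Then $K=(A,A')$ for two flux leaves $A,A'$. There is a continuous family of geodesics over $[A,A']$ joining $\ell_A$ to $\ell_{A'}$, whose union is closed. It is spanned by two points of $S$ over each of at most two subintervals.
\end{lemma}

\begin{proof}
Suppose first that no two null cuts cross. Their parts missing a fixed point of $S$ are nested or disjoint. So the indicator functions of these parts, together with $1$, span an algebra, on which the flux vanishes. If every pair $s\in Z$, $s'\notin Z$ were separated by a null cut, then by compactness the indicator of $Z$ would belong to this algebra. Hence some such pair is separated by no null cut. Use the geodesics spanned by this pair.

Suppose now that two null cuts cross, and let $a,b,L_0$ be as in Lemma \ref{cuts}. By symmetry assume that $L\le L_0$, that the upper cut has part $\{a,j\}$, and that the lower cut has part $\{j,b\}$. The set $\{j\}$ has nonzero flux, hence so does $\{b\}$. Discard the upper cuts with part $\{a,j\}$. The remaining null cuts do not cross, and we choose $s,s'$ as before.

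If the pair is $\{j,b\}$, its geodesics escape at or before $L_0$. If it misses $\{a,j,b\}$, no discarded cut separates it. The remaining possibility is a pair $\{a,s'\}$ with $s'\notin\{j,b\}$. Then use $\{a,s'\}$ below $L_0$ and $\{b,s'\}$ above $L_0$. No upper null cut separates $b$ from $s'$. Such a cut would have $a$ and $s'$ in one part, and also $j$, since upper cuts do not cross. By Lemma \ref{cuts}(ii) it could not cross the lower cut $\{j,b\}$. So its other part would be $\{b\}$, which has nonzero flux.

In every case, take the maximal subinterval of $K$ about $L$ on which the chosen geodesics exist. Outside this subinterval they accumulate only in end leaves whose cuts are not null. These are flux leaves. Flux leaves are comparable, so there is at most one at each end.

Suppose that there is none at some end. Then a geodesic $\ell$ of the family bounds a properly embedded half plane spanned by two fixed points of $S$. By Lemma \ref{thin}, the half plane lies within $\rho$ of $\ell$. Every leaf in a small uniform neighborhood of $\ell$ lies in $K$, or is covered by Lemma \ref{constant} at a flux end leaf. So it meets $\sigma$ for almost all $n$, and these leaves are pairwise comparable. This contradicts Lemma \ref{proper}(ii).
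\end{proof}

\begin{lemma}\label{build}
If there is a flux leaf, then there is a curtain.
\end{lemma}

\begin{proof}
Consider the flux leaves together with all intervals $K$ to which Lemma \ref{strip} applies. This set is open. Indeed $\Phi\ne0$ near a flux leaf, by Lemma \ref{constant}. A nearby seam limit is therefore a flux leaf. Any other nearby leaf has jumps with at least two limit points, so it lies in an interval $K$, and we can take $Z=S\cap Y$.

The leaves of this set are pairwise comparable, so a component $I$ is an open interval. Let $P$ be the union of the geodesics of the flux leaves in $I$ and of the families given by Lemma \ref{strip}. All endpoints are images of points of $V_\infty$, which has only two images in a flux leaf. So the geodesics vary continuously.

To see that $P$ is closed, let points of $P$ converge to $x$. If infinitely many lie over one interval $[A,A']$ of Lemma \ref{strip}, then $x\in P$. Otherwise flux leaves of $I$ converge to $L_x$. Then $L_x$ is a seam limit, and $x$ lies on the geodesic spanned by $V_\infty$. By Lemma \ref{constant}, $L_x$ is a flux leaf, so $x\in P$.

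Use $V_\infty$ and $j$, and take the flux leaves as rungs. Conditions (C2) and (C3) hold, and so does (C1) in the strips. Let $A$ be a flux leaf. Some edges cross $A$ in the direction of the end of $\ell_A$ away from $j$. Their measures have an atom of mass at least $1/2$ in the limit, and this atom lies in $V_\infty\cap C(A)$. The same applies at the other end if $m(A)=0$. If $m(A)\ne0$, then $j\in C^*(A)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{qc}]
Take $x$ from Lemma \ref{link}. Define an integer valued step function $N$ on $\pin L_x$. It jumps by $\varepsilon_e$ at the end of the ray from $x$ through $z_e$, and by $-m(L_x)$ at $\pi_{L_x}(u_J)$. Its integral over the visual circle at $x$ is $-\theta(x)$ modulo $2\pi$. It has at most $D+1$ steps, and its values differ by at most $2D$. Since $\theta(x)$ is far from $0$, there are two steps of visual size at least $r^{-3}$ on which $N$ has different values.

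Choose a geodesic segment in $L_x$ joining the two half planes over these steps, within $C\log r$ of $x$. Its points have clearance tending to infinity. They see the jumps of $N$ in the directions of the jumps of $L_x$, up to an error tending to $0$.

There is $\delta>0$ such that, for almost all $n$, each point of the segment sees some step with visual size at least $\delta$. Otherwise we could choose base points from which the jumps become dense. In the limit leaf, however, the jumps accumulate on at most two points or on $\pi_L(S)$, and Lemma \ref{cuts}(i) applies.

Move along the segment by unit steps. We find a point $y_n$ which sees two steps of definite size with different values of $N$. Take these as base points, and let $L$ be the limit leaf. The jumps have limit points in both arcs between the two steps, and each arc has nonzero total weight. If $L$ is a seam limit, it is a flux leaf by Lemma \ref{constant}. If not, it lies in an interval $K$ to which Lemma \ref{strip} applies.

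In both cases there is a flux leaf. Lemma \ref{build} gives a curtain, contradicting Proposition \ref{nocurtain}.
\end{proof}

\section{Construction of the curve and the action of elements of $\pi_1(M)$}

\begin{proof}[Proof of the Theorem]
Let $J$ run over the closed arcs containing $u\in\uu$ in their interior. The sets $X(J)$ are nonempty, because $\uu$ is minimal. They leave every compact set as $J$ shrinks, because the measures $\nu_x$ are atomless and depend continuously on $x$. By Proposition \ref{qc} their visual diameters tend to $0$. Hence their closures in $\hh\cup\si$ meet in a single point $\varphi(u)\in\si$.

The image of the interior of $J$ lies in the closure of $X(J)$, so $\varphi$ is continuous. It is clearly equivariant. Its image is closed and invariant, so it is all of $\si$.

Let $L$ be a leaf and let $[a,b]$ be the fiber over $\zeta\in\pin L$, possibly with $a=b$. Let $J_a,J_b$ be neighborhoods of $a,b$. Points of $L$ close to $\zeta$ are within a uniformly bounded distance of $X(J_a)\cup X(J_b)$. The end of a ray to $\zeta$ is within such a distance of both sets. So $\varphi(a)=\varphi(b)$, and every sequence in $L$ converging to $\zeta$ converges to this point of $\si$. This gives the continuous extension and its compatibility with $\varphi$.

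Finally let $u_1,\dots,u_k$ have the same image $\xi$. Choose disjoint neighborhoods $J_i$ of these points. Each $X(J_i)$ is quasiconvex and accumulates at $\xi$. So a point far out on a ray to $\xi$ is within $R_0+1$ of all of them. By \eqref{box}, a box meets at most two of the sets $X(J_i)$. Hence $k$ is at most twice the largest number of boxes meeting a ball of radius $R_0+1$.
\end{proof}

\begin{proof}[Proof of the Corollary]
Let $g\ne1$ have attracting and repelling points $g^+,g^-\in\si$. The sets $\varphi^{-1}(g^\pm)$ are nonempty, invariant under $g$, and of bounded size. A power $h$ of $g$ fixes them pointwise. For any other point $u$ we have $\varphi(h^{\pm n}u)\to g^\pm$. So $h$ has no other fixed points. It moves each complementary interval away from an endpoint in $\varphi^{-1}(g^-)$ and toward an endpoint in $\varphi^{-1}(g^+)$. The fixed points therefore alternate as stated.

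Suppose that $J$ is the closure of a complementary arc of a nonempty closed invariant subset of $\uu$. Distinct translates of $J$ have disjoint interiors, so a box meets at most two of the corresponding sets $X(gJ)$. Hence the stabilizer of $J$ acts cocompactly on $X(J)$. This stabilizer fixes the image under $\varphi$ of an endpoint of $J$, so it is cyclic or trivial. The number of boxes meeting $X(J)$ inside a ball then grows at most linearly with the radius. But $X(J)$ contains a half plane of a leaf. That half plane has exponential area growth, and meets each box in at most one plaque. This contradiction shows that the action is minimal.
\end{proof}

\end{document}
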